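\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rqe}[theo]{Remark}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\B{\mathcal{B}}
\def\OO{\mathcal{O}}
\def\g{\mathfrak{g}}
\def\bb{\mathfrak{b}}
\def\n{\mathfrak{n}}
\def\St{\mathrm{St}}

\begin{document}
\title{Springer fibers and the Steinberg variety: failure of the Cohen-Macaulay property beyond two rows and two columns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $e$ be a complex nilpotent matrix and let $\B_e$ be its Springer fiber, with the reduced structure. We show that $\B_e$ is Cohen-Macaulay if $e^2=0$ or if $e$ has two Jordan blocks, and that both bounds are sharp. For almost all Jordan types, $\B_e$ fails Serre's condition $(S_2)$ and is not seminormal. The same failure occurs for the Steinberg variety of every reductive group whose Dynkin diagram contains $A_6$. We deduce it from a general constraint on the cross-ratios attached to a conic Lagrangian variety, which is contradicted by the involution theorem of Desargues.
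\end{abstract}

\section*{Introduction}

\paragraph{1.} Let $G$ be a connected complex reductive group with Lie algebra $\g$, nilpotent cone $\mathcal N$ and variety of Borel subalgebras $\B$. The Springer fiber over $e\in\mathcal N$ and the Steinberg variety are
$$\B_e=\{\bb\in\B\mid e\in\bb\},\qquad \St_G=\{(x,\bb,\bb')\in\mathcal N\times\B\times\B\mid x\in\bb\cap\bb'\}.$$
Both are equidimensional \cite{Spa82,Ste76}, and their homology and K-theory give the geometric constructions of representations of Weyl groups and Hecke algebras \cite{CG97}. Their singularities have mostly been studied one component at a time. In type A, F. Fung \cite{Fun03} proved that the components of $\B_e$ are smooth for hook and two-row Jordan types, and L. Fresse and A. Melnikov \cite{FM10} listed the types for which all components are smooth. The normality of the components of $\St_{GL_n}$ is the subject of a recent article by E. Bogdanova and D. Lee \cite{BL26}.

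\paragraph{2.} When $e^2=0$, N. Perrin and E. Smirnov \cite{PS12} proved that the components of $\B_e$ in type A are normal and Cohen-Macaulay. S. Jacques \cite{Jac22} extended this, in types A, B, D, to all orbit closures in $\B$ of the centralizer of $e$. Both proofs rest on Frobenius splitting. One would like to know how far such properties reach, and in particular whether $\B_e$ and $\St_G$ themselves are Cohen-Macaulay.

The components do not decide this question. A union of smooth varieties need not be Cohen-Macaulay, and a complete intersection may have very singular components. There is some favorable evidence. R. Bezrukavnikov and S. Riche \cite{BR12} proved that, if the nilpotency condition is dropped from the definition of $\St_G$, every component of the resulting variety is Cohen-Macaulay. Imposing nilpotency on these components gives Cohen-Macaulay schemes supported in $\St_G$, but they are in general not reduced.

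\paragraph{3.} We write $\lambda=(\lambda_1\geq\lambda_2\geq\cdots)$ for the Jordan type of $e\in\mathfrak{gl}_n$, and $\B_\lambda$ for $\B_e$. Our main results give a negative answer.

\begin{theo}\label{th:springer}
If the Young diagram of $\lambda$ contains $(5,3,3)$ or $(3,3,3,2,2,2,2)$, then $\B_\lambda$ is neither $(S_2)$ nor seminormal. In particular it is not Cohen-Macaulay. Such Springer fibers also exist in each of the types B, C, D.
\end{theo}

Only $O(n^3)$ partitions of $n$ avoid $(5,3,3)$, so the theorem applies to almost all nilpotent orbits of $\mathfrak{gl}_n$.

\begin{theo}\label{th:steinberg}
If the Dynkin diagram of $G$ contains $A_6$, then $\St_G$ is neither $(S_2)$ nor seminormal. This applies to $GL_n$ for $n\geq7$, to the types $B_n$, $C_n$, $D_n$ for $n\geq 7$, and to $E_7$ and $E_8$.
\end{theo}

In the other direction, we prove:

\begin{theo}\label{th:positive}
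If $\lambda$ has at most two columns or at most two rows, then $\B_\lambda$ is Cohen-Macaulay.
\end{theo}

\begin{cor}
The Springer fibers of all matrices with $e^k=0$ are Cohen-Macaulay if and only if $k\leq2$. The same is true for the nilpotent matrices with at most $k$ Jordan blocks.
\end{cor}

Theorems \ref{th:springer} and \ref{th:steinberg} come from a statement which involves no group. Let $Y$ be a smooth irreducible variety and $\Sigma\subset Y$ an irreducible closed subvariety of codimension two. Let $D_1,\dots,D_N$, with $N\geq4$, be prime divisors containing $\Sigma$, which are smooth and pairwise transverse at a general point of $\Sigma$. At such a point they define $N$ distinct lines in the normal plane to $\Sigma$. We thus have a rational map
$$\kappa\colon\Sigma\dashrightarrow M_{0,N}$$
to the moduli space of $N$ distinct points on $\PP^1$. We identify $Y$ with the zero section of $T^*Y$, and $T^*_DY$ denotes the conormal variety of a subvariety $D$.

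\begin{theo}\label{th:general}
Let $\Lambda\subset T^*Y$ be a closed conic Lagrangian subvariety containing $T^*_{D_i}Y$ for all $i$. If $\Lambda$ is $(S_2)$ or seminormal near some point of $\Sigma$, then $\kappa$ is dominant.
\end{theo}

\begin{rqe}\label{rq:defect}
The difference between dimension and depth is unbounded. It reaches at least $\lfloor n/7\rfloor$ on $\St_{GL_n}$, and at least $j$ on $\B_\lambda$ when $\lambda_{3j}\geq5$ (see Section \ref{sec:conclusion}).
\end{rqe}

\begin{rqe}
A failure of seminormality persists modulo almost all primes, whereas Frobenius split varieties are weakly normal \cite[Proposition 1.2.5]{BK05}. So the varieties of Theorems \ref{th:springer} and \ref{th:steinberg} have no Frobenius splitting in large characteristic.
\end{rqe}

\paragraph{4.} Near a suitable smooth component $Y$, a Springer fiber is a conic Lagrangian in $T^*Y$. We exhibit six divisors of $Y$ whose conormal varieties lie in the fiber, and for which $\kappa$ records the directions in which a point of the plane sees the six vertices of a complete quadrilateral. By Desargues' theorem these directions satisfy a relation. Theorem \ref{th:general} asks nothing of the remaining components of $\Lambda$. This is essential, because we have no description of them.

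Several tools are borrowed. Our gradings are the pyramids of A. Elashvili and V. Kac \cite{EK05}, and the description of flags by lattices is that of \cite{MV07}. For two columns we use the theorem of Perrin and Smirnov and a resolution due to R. Singh \cite{Sin18}. For two rows we use Fung's cup diagrams.

\paragraph{5.} We do not obtain a full classification. The Jordan types covered by neither Theorem \ref{th:springer} nor Theorem \ref{th:positive} are not treated, and we do not know whether $7$ is the least $n$ for which $\St_{GL_n}$ is not Cohen-Macaulay.

\paragraph{6.} Section \ref{sec:models} sets up the models, and Section \ref{sec:general} proves Theorem \ref{th:general}. In Section \ref{sec:failure} we apply it to the models and obtain Theorems \ref{th:springer} and \ref{th:steinberg}. Section \ref{sec:positive}, which is independent of the others, proves Theorem \ref{th:positive}.

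\paragraph{7.} Varieties are complex, reduced and possibly reducible. A reduced ring $R$ is seminormal if it contains every element $f$ of its total ring of fractions with $f^2,f^3\in R$. Being $(S_2)$, seminormal or Cohen-Macaulay is local for the smooth topology. We use two classical extension properties, in the analytic topology. On an equidimensional $(S_2)$ variety, holomorphic functions extend across closed analytic subsets of codimension at least two \cite{ST71}. On a seminormal variety, a continuous function which is holomorphic off a nowhere dense analytic subset is holomorphic \cite{GT80}.

\section{Models}\label{sec:models}

\subsection{Graded models}

Let $\g=\bigoplus_{i\in\mathbb Z}\g_i$ be the grading defined by a cocharacter $\gamma$ of the adjoint group, and let $e\in\g_1$. The Borel subalgebras contained in $\g_{\geq0}$ form a subvariety $Y\subset\B_e$, isomorphic to the flag variety of $\g_0$. We say that the grading is \emph{adapted} to $e$ if $\dim Y=\dim\B_e$.

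Complete $e$ to an $\mathfrak{sl}_2$-triple with $f\in\g_{-1}$. Let $S=e+\ker\mathrm{ad}\,f$ be the Slodowy slice, and let $\widetilde S\subset T^*\B$ and $\St_S\subset\St_G$ be its preimages. Since $G\times S\to\g$ is smooth, so is
\begin{equation}\label{eq:slice}
G\times\St_S\to\St_G.
\end{equation}
Recall that $\widetilde S$ is smooth of dimension $2\dim\B_e$ and that the canonical form of $T^*\B$ restricts to a symplectic form $\omega$ on it \cite[\S2.1]{Gin09}. Recall also that $\St_G$ is, up to a sign on one factor, the union of the conormal bundles of the $G$-orbits in $\B\times\B$ \cite[\S3.3]{CG97}. Its subvarieties are therefore isotropic. By dimension, $\B_e$ is Lagrangian in $\widetilde S$, and $\St_S$ is Lagrangian in $\widetilde S\times\widetilde S$ for the form $(\omega,-\omega)$.

\begin{prop}\label{prop:conic}
Assume that the grading is adapted. Then a neighborhood of $Y$ in $\B_e$ is isomorphic to a closed conic Lagrangian subvariety of $T^*Y$, with $Y$ as zero section. Likewise, a neighborhood of $Y\times Y$ in $\St_S$ is isomorphic to a closed conic Lagrangian subvariety of $T^*(Y\times Y)$.
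\end{prop}
\begin{proof}
Let $\C^*$ act on $\widetilde S$ by $s\cdot(x,\bb)=(s\gamma(s)^{-1}x,\gamma(s)^{-1}\bb)$. This action preserves $\B_e$, fixes $Y$ pointwise and gives $\omega$ weight one. At a point of $Y$, the form $\omega$ pairs the tangent weight spaces of weights $0$ and $1$ perfectly. As $\dim\widetilde S=2\dim Y$, the first of them is the tangent space of $Y$ and there is no other weight. By \cite{BB73}, the points having a limit in $Y$ form an open subset $\Omega$, which is a vector bundle over $Y$ with the scaling action.

The contraction $\alpha$ of $\omega$ with the Euler field has weight one and vanishes on the Euler field. In local coordinates $(y,\eta)$ on the bundle it is thus of the form $\sum a_{ij}(y)\eta_i\,dy_j$. Since $d\alpha=\omega$ is nondegenerate, the matrix $(a_{ij})$ is invertible. It defines an isomorphism $\Omega\simeq T^*Y$ which takes $\alpha$ to the Liouville form. The required neighborhoods are $\B_e\cap\Omega$ and $\St_S\cap(\Omega\times\Omega)$, after a change of sign in the second factor.
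\end{proof}

Each component of a closed conic Lagrangian is the conormal variety of its intersection with the zero section \cite[\S1.3]{CG97}. This gives the following test.

\begin{lem}\label{lem:test}
Let $\Lambda\subset T^*Y$ be a closed conic Lagrangian and $D\subset Y$ a prime divisor. If a general point of $D$ is a limit of points of $\Lambda\setminus Y$, then $T^*_DY\subset\Lambda$.
\end{lem}

In type A we use the following gradings. Suppose that $\lambda$ has $r$ rows. Let $U=\C^r$, with basis $(\varepsilon_i)$, and choose intervals $I_1\supset\dots\supset I_r$ of integers with $\#I_i=\lambda_i$. Let $V=\bigoplus V_j$, where $V_j$ has basis the $\varepsilon_i$ such that $j\in I_i$. Let $e\colon V_j\to V_{j+1}$ send $\varepsilon_i$ to $\varepsilon_i$ if $j+1\in I_i$, and to $0$ otherwise. The nonzero $\dim V_j$ are the column lengths $\mu_j$ of $\lambda$, and $\dim\B_\lambda=\sum\binom{\mu_j}{2}$, so the grading is adapted. A point of $Y$ is a complete flag refining the filtration $(V_{\geq j})$, that is, a complete flag in each $V_j$.

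\subsection{Lattice models}

We say that a sequence $\nu_0,\dots,\nu_{k-1}$ of square-zero endomorphisms of $U$ is \emph{closed} if
$$(t-\nu_0)(t-\nu_1)\cdots(t-\nu_{k-1})=t^k\quad\text{in }\mathrm{End}(U)[t].$$
By homogeneity, $(\tau\nu_j)$ is then closed for all $\tau\in\C$. We put
$$g_j=(t-\tau\nu_0)\cdots(t-\tau\nu_{j-1}),\qquad L_j=g_jU[t].$$
The map $u\mapsto g_ju$ identifies $U$ with $L_j/L_{j+1}$, and $t$ acts on this quotient as $\tau\nu_j$. Hence every $\nu_j$-stable subspace $E\subset U$ defines a $\C[t]$-submodule
$$L_j(E)=g_jE+L_{j+1}.$$
These submodules vary algebraically with $\tau$. Two kinds of them are constant:
\begin{equation}\label{eq:ends}
\begin{aligned}
L_0(E)&=E+tU[t]&&\text{if }\nu_0U\subset E,\\
L_{k-1}(E)&=t^{k-1}E+t^kU[t]&&\text{if }\nu_{k-1}E=0.
\end{aligned}
\end{equation}
In the first line, the left side is contained in the right side and has the same codimension. The second line follows from $g_{k-1}=t^{k-1}+t^{k-2}\tau\nu_{k-1}$.

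\subsection{Two reductions}

\begin{lem}\label{lem:rows}
Let $\lambda'$ consist of the first $r$ rows of $\lambda$, and $\lambda''$ of the others. Then an open subset of $\B_\lambda$ is a homogeneous fibration with fiber $\B_{\lambda'}\times\B_{\lambda''}$.
\end{lem}
\begin{proof}
Regard $\C^n$ as a $\C[t]$-module through $e$, and let $m=|\lambda'|$. The type of a submodule of dimension $m$ is contained in $\lambda$, so it is dominated by $\lambda'$. Having type $\lambda'$ is therefore an open condition on the $m$-dimensional member of a flag. A cyclic submodule of maximal length is a direct summand. By induction so is every submodule of type $\lambda'$, with a complement of type $\lambda''$. These submodules thus form a single orbit under the centralizer of $e$, and our open subset fibers over this orbit.
\end{proof}

\begin{lem}\label{lem:levi}
For a Levi subgroup $M\subset G$, an open subset of $\St_G$ is isomorphic to $G\times^M\St_M$.
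\end{lem}
\begin{proof}
Let $P$, $P^-$ be opposite parabolic subgroups with intersection $M$. The preimage in $\B\times\B$ of the open orbit $G/M\subset G/P\times G/P^-$ is $G\times^M(\B_M\times\B_M)$, where $\B_M$ is the flag variety of $M$. Its $G$-orbits, and their conormal bundles, are induced from the $M$-orbits of $\B_M\times\B_M$ and their conormal bundles.
\end{proof}

\section{Conic Lagrangians, general case}\label{sec:general}

We prove Theorem \ref{th:general}. The hypothesis on $\Lambda$ will provide vector fields which move one of the divisors and preserve the others.

\subsection{Context}

Write $\Lambda$ as a union of conormal varieties of irreducible subvarieties of $Y$. Let $D$ be the union of those subvarieties which are divisors containing $\Sigma$. It contains the $D_i$, and possibly more. Over a neighborhood of a general point $y\in\Sigma$ we have
$$T^*_DY\subset\Lambda\subset Y\cup T^*_DY\cup T^*_\Sigma Y,$$
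and both $\Sigma$ and $D\setminus\Sigma$ are smooth.

Let $H=\PP(T^*_DY)$. The proper map $H\to D$ is bijective over the smooth locus of $D$. Each component of $H$ has dimension $\dim Y-1$ and dominates a component of $D$, so the preimage of $\Sigma$ has dimension at most $\dim\Sigma$. The fiber of $H$ over the general point $y$ is therefore finite. We may also assume that $\Lambda$ is $(S_2)$ or seminormal near $y$. From now on we work in a small analytic neighborhood of $y$.

\begin{lem}\label{lem:field}
Let $\xi$ be a vector field near $y$ which vanishes at every point of $\Sigma$, and let $j\in\{1,\dots,N\}$. There is a vector field $\theta$ near $y$ such that $\theta$ is tangent to $D_i$ for all $i\neq j$, and $\theta-\xi$ is tangent to $D_j$.
\end{lem}
\begin{proof}
Since $H\to D$ is proper with finite fiber over $y$, we may shrink the neighborhood so that $H$ is a disjoint union of two closed analytic subsets $H'$ and $H''$, where the only point of $H'$ over $y$ is the conormal direction of $D_j$. Let $\Lambda'$ and $\Lambda''$ be the closed cones over $H'$ and $H''$. The $D_i$ are smooth at $y$ with distinct conormal directions. After shrinking again, we thus have $T^*_{D_j}Y\subset\Lambda'$ and $T^*_{D_i}Y\subset\Lambda''$ for $i\neq j$. The two cones meet only in the zero section. As $H\to D$ is injective outside the preimage of $\Sigma$, we get
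\begin{equation}\label{eq:separate}
\Lambda'\cap\Lambda''\subset\Sigma.
\end{equation}

Let $\sigma$ be the symbol of $\xi$, a fiberwise linear function on $T^*Y$. It vanishes on $Y\cup T^*_\Sigma Y$. Define a function $\varphi$ on $\Lambda$ by
$$\varphi=\sigma\ \text{ on }\Lambda',\qquad\varphi=0\ \text{ on }\Lambda\setminus\Lambda'.$$
It is equal to $\sigma$ on the open set $\Lambda\setminus\Lambda''$ and to $0$ on the open set $\Lambda\setminus\Lambda'$. By (\ref{eq:separate}), it is holomorphic outside $\Sigma$, which has codimension two in $\Lambda$. It is also continuous, because $|\varphi|\leq|\sigma|$. Under either hypothesis on $\Lambda$, it is therefore the restriction of a holomorphic function $\Phi$ defined near $y$ in $T^*Y$.

Expand $\Phi$ according to the degree in the fiber variables. Since $\Lambda$ is conic and $\varphi$ is homogeneous of degree one, the term of degree one still restricts to $\varphi$. This term is the symbol of a vector field $\theta$. A vector field is tangent to a smooth divisor exactly when its symbol vanishes on the conormal bundle, so $\theta$ has the required properties.
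\end{proof}

\subsection{Proof of Theorem \ref{th:general}}

Choose coordinates $(u,v,z)$ near $y$, with $z$ a system of coordinates on $\Sigma$, such that $D_1=\{u=0\}$ and $D_2=\{v=0\}$. For $i\geq3$, the divisor $D_i$ has an equation
$$f_i\equiv v-c_i(z)u\mod (u,v)^2,$$
where the $c_i$ do not vanish. The functions $c_i/c_3$, for $i\geq4$, are the coordinates of $\kappa$.

Fix $j\geq4$ and apply Lemma \ref{lem:field} to $\xi=u\,\partial/\partial v$. As $\theta$ is tangent to $D_1$ and $D_2$, we have $\theta u=au$ and $\theta v=bv$ for some functions $a$, $b$. In particular $\theta$ is tangent to $\Sigma$ and preserves $(u,v)^2$. On $D_i$, modulo $u^2$, we find
$$\theta f_i\equiv\big((b-a)c_i-\theta c_i\big)u,\qquad \xi f_i\equiv u.$$
The tangency conditions now give $\theta c_i=(b-a)c_i-\delta_{ij}$ on $\Sigma$, for all $i\geq3$. Hence
$$\theta(c_i/c_3)=-\delta_{ij}/c_3\quad\text{on }\Sigma,\qquad i\geq4.$$
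Since $j\geq 4$ is arbitrary, the differential of $\kappa$ at $y$ is surjective. \qed

\section{Failure for Springer fibers and Steinberg varieties}\label{sec:failure}

\subsection{Two lemmas}

Let $Y$ be smooth and irreducible. Suppose that over a dense open subset of $Y$ we are given a bundle of projective planes, two sections $p$, $p'$ and four families of lines. Let $\Sigma$ be a component of the locus $p=p'$. We assume that the following hold at a general point of $\Sigma$:
\begin{enumerate}
\item[(i)] the sections $p$ and $p'$ are transverse, so that $\Sigma$ has codimension two;
\item[(ii)] the four lines miss $p$ and meet pairwise in six distinct points, called the vertices;
\item[(iii)] the six lines joining $p$ to the vertices are distinct.
\end{enumerate}
For a vertex $q$, the locus where $p$, $p'$, $q$ are collinear is a divisor which is smooth at a general point of $\Sigma$. We denote by $D_q$ the closure of its component containing $\Sigma$.

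\begin{lem}\label{lem:desargues}
A closed conic Lagrangian in $T^*Y$ which contains the six varieties $T^*_{D_q}Y$ is neither $(S_2)$ nor seminormal.
\end{lem}
\begin{proof}
By (i), the normal plane to $\Sigma$ is the tangent plane of $\PP^2$ at $p$, and $D_q$ defines in it the direction of the line $pq$. So $\kappa$ records the projections of the vertices from $p$. View $\PP^2\setminus\{p\}$ as the total space of $\OO_{\PP^1}(1)$. The four lines are then the graphs of binary linear forms $s_1,\dots,s_4$, and the vertices project to the zeros of the forms $s_a-s_b$. We have
$$(s_1-s_2)(s_3-s_4)-(s_1-s_3)(s_2-s_4)+(s_1-s_4)(s_2-s_3)=0.$$
Thus the three pairs of opposite vertices define linearly dependent quadratic forms, which is Desargues' involution theorem. This fails for three general pairs of points of $\PP^1$. So $\kappa$ is not dominant, and Theorem \ref{th:general} applies.
\end{proof}

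Let now $U=\C^3$. We regard a flag in $U$ as a pair $F=(p,\ell)$ of a point of $\PP(U)$ and a line through it. Consider a point $p_0$, three flags $F_j=(p_j,\ell_j)$ for $j=1,2,3$, and a line $\ell_4$. We take $p=p_0$, $p'=p_1$ and the four lines
\begin{equation}\label{eq:quad}
\ell_2,\quad\ell_3,\quad\ell_4,\quad m'=p_2p_3.
\end{equation}

\begin{lem}\label{lem:closed}
Assume that the lines (\ref{eq:quad}) are in general position. Let $q$ be a vertex such that $p_0$, $p_1$, $q$ are distinct and collinear. Then there is a closed sequence $\nu_0,\dots,\nu_4$ such that $\nu_0U\subset p_0$, $\nu_1\neq0$, $\nu_j$ stabilizes $F_j$ for $j=1,2,3$, and $\nu_4\ell_4=0$.
\end{lem}
\begin{proof}
We represent points by vectors and lines by linear forms, and we put $z=1/t$. For a point $a$ on a line $m$, the endomorphism $a\otimes m$ has square zero and stabilizes every flag containing $a$ or $m$. For incident points and lines we have
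\begin{equation}\label{eq:add}
\begin{aligned}
(1+z\,a\otimes m)(1+z\,b\otimes m)&=1+z\,(a+b)\otimes m,\\
(1+z\,a\otimes m)(1+z\,a\otimes \ell)&=1+z\,a\otimes(m+\ell).
\end{aligned}
\end{equation}
Let $m$ be the line through $p_0$, $p_1$, $q$, and scale the vectors so that $q=p_0+p_1$. Put $\nu_0=p_0\otimes m$ and $\nu_1=p_1\otimes m$. Then $(1-z\nu_0)(1-z\nu_1)=1-z\,q\otimes m$. It remains to arrange that
$$(1-z\nu_2)(1-z\nu_3)(1-z\nu_4)=1+z\,q\otimes m.$$
By (\ref{eq:add}), the following choices do so, the unnamed $\nu_j$ being zero.
\begin{enumerate}
\item[-] If $q=p_j$ with $j\in\{2,3\}$, take $\nu_j=-q\otimes m$.
\item[-] If $q=\ell_i\cap\ell_j$ with $2\leq i<j\leq4$, write $m=a\ell_i+b\ell_j$. Take $\nu_i=-a\,q\otimes\ell_i$ and $\nu_j=-b\,q\otimes\ell_j$.
\item[-] If $q=m'\cap\ell_4$, write $m=am'+b\ell_4$ and $q=p_2+p_3$. Take $\nu_2=-a\,p_2\otimes m'$, $\nu_3=-a\,p_3\otimes m'$ and $\nu_4=-b\,q\otimes\ell_4$. \qedhere
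\end{enumerate}
\end{proof}

\subsection{Applying to the models}

In each of the three cases below we check (i), (ii), (iii). We then construct a curve in the Lagrangian of Proposition \ref{prop:conic} which leaves the zero section at a general point of $D_q$. Lemmas \ref{lem:test} and \ref{lem:desargues} then show that this Lagrangian is neither $(S_2)$ nor seminormal.

\subsubsection{Three rows}\label{sec:three}

Let $\lambda$ have three rows, with $\lambda_1\geq5$ and $\lambda_3\geq3$. Take $I_i=[0,\lambda_i-1]$ if $\lambda_i\geq4$, and $I_i=[1,3]$ if $\lambda_i=3$. Then $V_0$ is a subspace of $U=\C^3$, we have $V_1=V_2=V_3=U$, and $V_4$ is a quotient of $U$. A point of $Y$ gives three flags $F_1$, $F_2$, $F_3$ in $U$. It also gives a point $p_0$, the one-dimensional member of the flag in $V_0$, and a line $\ell_4$, the preimage in $U$ of the hyperplane of the flag in $V_4$.

Let $\Sigma=\{p_0=p_1\}$. Condition (i) holds because $F_1$ varies freely. The map $V_0\to V_4$ is nonzero on $\varepsilon_1$, so $p_0\notin\ell_4$ in general. Moreover $\ell_2$, $\ell_3$, $m'$ are three general lines, independent of $p_0$ and $\ell_4$. This gives (ii) and (iii).

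Consider the flag of $V$ defined by a general point of $D_q$. It contains $p_0\oplus V_{\geq1}$, and it contains the sum of $V_{\geq5}$ and the hyperplane of $V_4$. The quotient of these two members is the $11$-dimensional module
$$Q=\big(p_0+tU[t]\big)\big/\big(t^4\ell_4+t^5U[t]\big).$$
Take the closed sequence of Lemma \ref{lem:closed}. By (\ref{eq:ends}), we have $Q=L_0(p_0)/L_4(\ell_4)$ for every $\tau$. Refine the chain
$$L_0(p_0)\supset L_1\supset L_2\supset L_3\supset L_4\supset L_4(\ell_4)$$
by the submodules $L_j(E)$, for $E$ a member of $F_j$ and $j=1,2,3$. This is a complete flag of submodules of $Q$. Keeping the rest of the flag of $V$ fixed, we obtain a curve in $\B_\lambda$ which passes through the given point at $\tau=0$. For $\tau\neq0$ it lies outside $Y$, since $e$ acts on $L_1/L_2$ as $\tau\nu_1\neq0$.

\subsubsection{Seven rows}\label{sec:seven}

Let $\lambda$ have seven rows, with $\lambda_3\geq3$ and $\lambda_7\geq2$. Take $I_i=[0,\lambda_i-1]$. Then $V_0=V_1=U=\C^7$, and $V_2$ is a quotient of $U$ of dimension at least three. A point of $Y$ gives two flags $F_0$, $F_1$ in $U$. It also gives the preimage $C\subset U$ of the member of codimension three of the flag in $V_2$.

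On a dense open subset, $F_0$ and $F_1$ are opposite. They determine a decomposition into lines $U=E_1\oplus\dots\oplus E_7$, such that the members of $F_0$ are the $\bigoplus_{i\leq a}E_i$ and those of $F_1$ are the $\bigoplus_{i\geq a}E_i$. Where no $E_i$ lies in $C$, we get seven points $p_1,\dots,p_7$ of the plane $\PP(U/C)$, which vary freely for fixed $C$. We take $p=p_1$, $p'=p_2$ and the four lines
$$p_3p_4,\quad p_4p_5,\quad p_5p_6,\quad p_6p_7.$$
Conditions (i), (ii), (iii) follow. A vertex $q$ is either a point $p_j$, or the intersection of $p_ip_{i+1}$ and $p_jp_{j+1}$ with $j\geq i+2$. We attach to it disjoint intervals $J_a$, namely $\{1,2\},\{j\}$ in the first case and $\{1,2\},\{i,i+1\},\{j,j+1\}$ in the second.

At a general point of $D_q$, choose vectors $u_a\in\bigoplus_{i\in J_a}E_i$ which all lift the same representative of $q$. Choose also linear forms $m_a$ on $U/C$, with $m_a$ vanishing on the $p_i$ for $i\in J_a$, such that $m_1\neq0$ and $\sum m_a=0$. This is possible because $p_j$ lies on $p_1p_2$ in the first case, and because the three lines are concurrent in the second. Every $m_a$ vanishes on $q$.

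On $U$, write $m_a=m_a^++m_a^-$, where $m_a^+$ vanishes on $E_i$ for $i\leq\max J_a$ and $m_a^-$ vanishes on $E_i$ for $i\geq\min J_a$. Put
$$\nu_0=\sum u_a\otimes m_a^+,\qquad\nu_1=\sum u_a\otimes m_a^-,\qquad\nu_2=-\sum u_a\otimes m_a.$$
Then $\nu_0$ is nonzero and stabilizes $F_0$, and $\nu_1$ stabilizes $F_1$. We also have $\nu_2C=0$ and $\nu_2U\subset C$. As the $J_a$ are disjoint intervals, each number $m_a^\pm(u_b)$ is either $0$ or $m_a(q)=0$. So all products $\nu_i\nu_j$ vanish. Since $\nu_0+\nu_1+\nu_2=0$, the sequence is closed.

By (\ref{eq:ends}), the module $L_0/L_2(C)$ does not depend on $\tau$, and it is the quotient of $V$ by a member of our flag. Refine $L_0\supset L_1\supset L_2\supset L_2(C)$ by $F_0$, by $F_1$ and by the given flag in $U/C$. This defines a curve in $\B_\lambda$ as before. It leaves $Y$ because $\nu_0\neq0$.

\subsubsection{The Steinberg variety of $GL_7$}\label{sec:st}

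Let $\lambda=(3,2,2)$, with $I_1=[0,2]$ and $I_2=I_3=[1,2]$. Then $V_1=V_2=U=\C^3$, and $V_0$ is a fixed point $p_0$ of $\PP(U)$. We write a point of $Y\times Y$ as
$$\big((F_1,F_2),(F_4,F_3)\big),\qquad F_j=(p_j,\ell_j).$$
We take $\Sigma=\{p_1=p_0\}\subset Y\times Y$ and the lines (\ref{eq:quad}). The four flags vary freely, so (i), (ii), (iii) hold.

At a general point of $D_q$, take the closed sequence of Lemma \ref{lem:closed}. Note that $\nu_4$ stabilizes $F_4$, since it kills $\ell_4$. From $g_5=t^5$ and $\nu_3^2=\nu_4^2=0$ we get
$$g_3=t\,(t+\tau\nu_4)(t+\tau\nu_3).$$
The $7$-dimensional module $L_0(p_0)/L_3$ therefore carries two chains of submodules,
$$L_0(p_0)\supset L_1\supset L_2\supset L_3\quad\text{and}\quad L_0(p_0)\supset tU[t]\supset t(t+\tau\nu_4)U[t]\supset L_3.$$
Refine the first by $F_1$, $F_2$ and the second by $F_4$, $F_3$. After trivializing this family of vector spaces, we have a curve in $\St_{GL_7}$ through the given point. By the smoothness of (\ref{eq:slice}), its germ is conjugate to an analytic curve in $\St_S$ through the same point. For $\tau\neq0$, the endomorphism acts nontrivially on the subquotient $L_1/L_2$ of the first flag. This property is invariant under conjugation, so the curve leaves $Y\times Y$.

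\subsection{Conclusion}\label{sec:conclusion}

Let $\lambda$ be as in Theorem \ref{th:springer}, and let $\lambda'$ consist of its first three or its first seven rows. By Section \ref{sec:three} or \ref{sec:seven}, the variety $\B_{\lambda'}$ is neither $(S_2)$ nor seminormal. Lemma \ref{lem:rows}, used at a smooth point of $\B_{\lambda''}$, gives the same for $\B_\lambda$.

For the other classical types, take $e$ of Jordan type $(k,k,k)$ in $\mathfrak{sp}_{3k}$ with $k\geq10$ even, or of type $(k,k,k)$ or $(k,k,k,1)$ in an orthogonal Lie algebra with $k\geq11$ odd. These elements are even, so half of the Dynkin grading is adapted. The five highest graded pieces of the natural representation span an isotropic submodule of type $(5,5,5)$, and $Y$ is the product of their flag varieties with a further flag variety. The curves of Section \ref{sec:three} modify the flag only inside this isotropic submodule. They thus define curves in $\B_e$, and the argument applies without change. This proves Theorem \ref{th:springer}.

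Section \ref{sec:st} and the smoothness of (\ref{eq:slice}) prove Theorem \ref{th:steinberg} for $GL_7$. The Steinberg variety depends only on the Dynkin diagram, so Lemma \ref{lem:levi} gives the general case.

Finally, dimension and depth add up at closed points of a product. Remark \ref{rq:defect} follows from Lemma \ref{lem:levi}, applied to a Levi subgroup with $\lfloor n/7\rfloor$ factors $GL_7$, and from Lemma \ref{lem:rows}, applied $j$ times with $r=3$.

\section{Cohen-Macaulayness for two columns and two rows}\label{sec:positive}

\subsection{Two columns}

Let $e\in\mathfrak{gl}_n$ have square zero and rank $r$, and let $\mathbb O$ be its orbit. Let $B$ be the standard Borel subgroup of $G=GL_n$, and $\n$ the nilradical of its Lie algebra. The variety $\{g\in G\mid g^{-1}eg\in\n\}$ maps onto $\B_e$ and onto the variety $\mathbb O\cap\n$, by smooth morphisms with connected fibers. It is thus enough to treat $\mathbb O\cap\n$. Its components are normal and Cohen-Macaulay, because those of $\B_e$ are \cite{PS12} (see also \cite{Jac22}).

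Let $P\supset B$ be the stabilizer of $\C^r$, with nilradical $\n_P$, and let $W^P$ be the set of minimal coset representatives. The map $x\mapsto(\mathrm{Im}\,x,x)$ identifies $\mathbb O$ with an open subset of $T^*(G/P)=G\times^P\n_P$. The condition $x\in\n$ defines the union of the conormal bundles $N_w$ of the Schubert cells $BwP/P$. So the components of $\mathbb O\cap\n$ are the nonempty varieties $X_w=\mathbb O\cap\overline{N_w}$, for $w\in W^P$. Let $\Delta_w$ be the Pl\"ucker coordinate indexed by $w$.

\begin{lem}\label{lem:reduced}
The zero scheme of $\Delta_w$ on $X_w$ is a reduced Cartier divisor, possibly empty.
\end{lem}
\begin{proof}
We use the resolution of \cite{Sin18}. The subspace $\mathfrak u=\n_P\cap w^{-1}\n w$ is $B$-stable, because $\n_P$ is abelian and $w$ sends the positive roots of the Levi subgroup to positive roots. A reduced word for $w$, with minimal parabolic subgroups $P_1,\dots,P_k$, gives a proper surjection
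$$P_1\times^B\cdots\times^BP_k\times^B\mathfrak u\to\overline{N_w}.$$
Its source is a vector bundle over the Bott-Samelson variety. The latter is covered by charts $\C^k$ in which each coordinate parametrizes one root subgroup. Root subgroups act on $\bigwedge^r\C^n$ by polynomials of degree at most one. In each chart, $\Delta_w$ is therefore a nonzero polynomial of degree at most one in each variable, so it is squarefree.

If $\Delta_w$ vanished to order at least two along a prime divisor of the normal variety $X_w$, its pullback would have a multiple component, by surjectivity. So its zero scheme on $X_w$ is generically reduced. This scheme is Cohen-Macaulay, hence reduced.
\end{proof}

Order the components by a total order refining the Bruhat order, and let $X'$ be the union of those which precede $X_w$. The section $\Delta_w$ vanishes on $X'$. Its zeros on $X_w$ lie over smaller Schubert cells, so they belong to $X'$. The scheme $X_w\cap X'$ is thus contained in the divisor of Lemma \ref{lem:reduced} and has the same support, so the two are equal. In particular $X_w\cap X'$ is empty, or Cohen-Macaulay of codimension one. The exact sequence
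$$0\to\OO_{X_w\cup X'}\to\OO_{X_w}\oplus\OO_{X'}\to\OO_{X_w\cap X'}\to0$$
shows by induction that $\mathbb O\cap\n$ is Cohen-Macaulay.

\subsection{Two rows}

We now consider all chains of submodules $\C[t]^2=L_0\supset L_1\supset\dots\supset L_n$ with $L_{j-1}/L_j\simeq\C[t]/(t)$. They form an iterated $\PP^1$-bundle. Let $X_{n,l}$ be the closed subvariety where $L_n\subset t^lL_0$, which is empty if $2l>n$. For $2l\leq n$, the open subset $X_{n,l}\setminus X_{n,l+1}$ is a homogeneous fibration with fiber $\B_{(n-l,l)}$, over an orbit of $GL_2(\C[t]/(t^n))$. It is thus enough to treat $X_{n,l}$.

A \emph{cup diagram} on $[1,n]$ is a set $T$ of disjoint noncrossing pairs $i<j$, called cups, such that every integer lying between the ends of a cup belongs to a cup. Let $X_T$ be defined by the equations
\begin{equation}\label{eq:cup}
L_j=t^{(j-i+1)/2}L_{i-1},\qquad(i,j)\in T.
\end{equation}
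The cups inside $(i,j)$ force $L_{j-1}=t^{(j-i-1)/2}L_i$, so each equation selects a section of the $j$-th $\PP^1$-bundle. Hence, if $T$ has $l$ cups, $X_T$ is an iterated $\PP^1$-bundle of dimension $n-l$. It is contained in $X_{n,l}$.

\begin{lem}\label{lem:cups}
If $X_R\subset X_T$, then $T\subset R$.
\end{lem}
\begin{proof}
View a chain as a walk in the tree of homothety classes of lattices. The walk of a general point of $X_R$ reaches a new vertex at each step, except at the right end of a cup, where it undoes the step made at the left end. So $L_{i-1}$ and $L_j$ are homothetic only if $[i,j]$ is a union of cups of $R$. This applies to every $(i,j)\in T$. By induction on $j-i$, the cups of $T$ inside $(i,j)$ belong to $R$, and then so does $(i,j)$.
\end{proof}

\begin{prop}
For $2l\leq n$, the variety $X_{n,l}$ is the union of the $X_T$ where $T$ has $l$ cups, and it is Cohen-Macaulay.
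\end{prop}
\begin{proof}
We argue by induction on $n$, the case $l=0$ being clear. Let $l\geq1$ and put
$$X=X_{n,l},\qquad A=X_{n-1,l-1},\qquad D=X_{n-1,l}\subset A.$$
Then $A$ is Cohen-Macaulay of dimension $n-l$, and $D$ is empty or Cohen-Macaulay of dimension $n-l-1$. So the ideal $I$ of $D$ is a maximal Cohen-Macaulay $\OO_A$-module.

Forgetting $L_n$ maps $X$ to $A$. The preimage of $D$ is the whole $\PP^1$-bundle $\PP_D$. Over $A\setminus D$, the map
$$L_{n-1}/tL_{n-1}\to t^{l-1}L_0/t^lL_0$$
is nonzero. It is not bijective, because $n-1>2l-2$. Its kernel determines $L_n$, so $X\to A$ is an isomorphism there. Over a component $X_T$ of $A$, the inverse extends to a section with image $X_{T\cup\{(i,n)\}}$, where $i$ is the last unpaired point of $T$. Let $\Gamma$ be the union of these images. Then $\Gamma\to A$ is finite and birational, and $X=\Gamma\cup\PP_D$. This proves the first assertion.

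We claim that $I\OO_\Gamma=I$, where we regard $\OO_\Gamma$ as a sheaf on $A$. Let $\eta$ be the generic point of a component $X_R$ of $D$. By Lemma \ref{lem:cups}, the components of $A$ through $\eta$ are of the form $X_{R\setminus\{c\}}$, with $c$ a cup of $R$. The ideal of the equation (\ref{eq:cup}) for $c$ vanishes on all the other components through $\eta$. On $X_{R\setminus\{c\}}$ it defines the reduced divisor $X_R$. Consequently the maximal ideal $I_\eta$ of $\OO_{A,\eta}$ is the Jacobson radical of the normalization $\prod_c\OO_{X_{R\setminus\{c\}},\eta}$, and so it is stable under $\OO_\Gamma$. The quotient $I\OO_\Gamma/I$ is therefore supported in codimension at least two. As $I$ is maximal Cohen-Macaulay and $I\OO_\Gamma$ is torsion-free, this quotient is zero.

The ideal of $\PP_D$ in $X$ is $I\OO_X$. It vanishes on $\PP_D$, so it maps isomorphically onto $I\OO_\Gamma$. We obtain an exact sequence
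$$0\to I\OO_\Gamma\to\OO_X\to\OO_{\PP_D}\to0.$$
By the claim, the direct image of the left term under the finite map $\Gamma\to A$ is $I$. This term is thus Cohen-Macaulay of dimension $n-l$. So is the right term, unless it is zero. Hence $X$ is Cohen-Macaulay.
\end{proof}

This completes the proof of Theorem \ref{th:positive}.

\end{document}
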